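\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{proposition}{section}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\A{\mathcal{A}}
\def\C{\mathcal{C}}
\def\I{\mathcal{I}}
\def\K{\mathcal{K}}
\def\M{\mathcal{M}}
\def\St{\mathcal{S}}
\def\d{\partial}
\def\tri{\triangleright}
\def\im{\operatorname{im}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}
\def\Tor{\operatorname{Tor}}
\def\Hom{\operatorname{Hom}}
\def\sHom{\underline{\operatorname{Hom}}}

\begin{document}

\title{Complete knot and link invariants from contact homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
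We prove that fully noncommutative knot contact homology is a complete
invariant of oriented knots, already in degree $0$ and without the
enhancement of Ekholm, Ng and Shende. The corresponding cord algebra
is a complete invariant of links. By contrast, Ng's original knot DGA
over $\Z$ is not complete, even up to mirrors and inverses.
\end{abstract}

\maketitle

%*********************************************************************
\section{Introduction}

The conormal construction turns a knot in $\R^3$ into a Legendrian
torus, and so turns Legendrian invariants into knot invariants. It led
Ng \cite{Ng1} to the knot DGA, a differential graded algebra over $\Z$
built from a braid. The main theorem of \cite{Ng1} says that the stable
tame isomorphism class of this algebra depends only on the closure of
the braid. The knot DGA was later lifted to an algebra over
$\Z[\lambda^{\pm1},\mu^{\pm1}]$ \cite{Ng3}, and then to a fully
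noncommutative algebra, in which $\lambda$ and $\mu$ do not commute with
the other generators \cite{EENS,Ng4}. The homology $HC_*(K)$ of this last
algebra is the Legendrian contact homology of the conormal torus
\cite{EENS}, and it is what we mean by knot contact homology.

Our subject is the converse of the invariance theorem. The question of
completeness was raised in \cite{Ng3,Ng4} and left open in
\cite{GL,ENS}. It is known that $HC_0$ detects the unknot
\cite{Ng3,CELN}, and that it detects each torus knot and the properties
of being cabled or composite \cite{GL}. Shende \cite{Sh} proved that the
parametrized Legendrian conormal itself determines a knot or nonsplit
link. The result closest to ours is due to Ekholm, Ng and Shende
\cite{ENS}, who obtained a complete invariant by enlarging the theory.
They add a cotangent fiber to the torus, and use $HC_0(K)$ together with
two new modules and a product between them. They point out that their
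argument depends on the fiber, and leave open whether $HC_0(K)$ suffices.

We show that it does. The ring $HC_0(K)$, with its elements $\lambda$
and $\mu$, determines the oriented knot $K$, and the analogous statement
holds for all links, split or not. If we forget $\lambda$ and $\mu$, then
the graded ring $HC_*(K)$ still determines $K$ up to mirrors and
inverses. Thus both parts of \cite[Theorem~1.1]{ENS} hold without
enhancement. We also show that some lift of the original knot DGA is
needed. On two-bridge knots its degree $0$ homology sees only the
determinant \cite{Ng2}, and we prove the same for the entire DGA.

Here is the idea of the main proof. Cieliebak, Ekholm, Latschev and Ng
\cite{CELN} identified $HC_0(K)$ with a subring $R$ of the group ring of
the knot group. We recover the whole group ring as the endomorphism ring
of an ideal $I\subset R$, and then pass from the group ring to the knot
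exactly as in \cite{Sh,ENS}. The difficulty is to recognize $I$ inside
$R$. We find that $I$ has a free resolution of period two, and deduce
that at most one other ideal can play the same role. A second such ideal
would produce a skew-hermitian form over a Laurent polynomial ring whose
determinant has odd span, which is impossible.

Two neighboring questions are not settled here. We do not decide whether
the intermediate invariant of \cite{Ng3}, with $\lambda$ and $\mu$
central, is complete. Also, for $HC_0$ as a bare ring, we determine the
knot (up to mirrors and inverses) only to within two possibilities.

Section~\ref{sec:defs} recalls the invariants and states the results.
Section~\ref{sec:cord} constructs the periodic resolution, and
Section~\ref{sec:complete} proves completeness for knots and links. In
Section~\ref{sec:unmarked} we forget $\lambda$ and $\mu$.
Section~\ref{sec:original}, which is independent of the three before it,
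treats the original knot DGA.

%*********************************************************************
\section{Definitions and main results}
\label{sec:defs}

\subsection{The invariants}
\label{ssec:invariants}

We use the terminology of \cite[Section~2]{Ng1}. Let $K$ be an oriented
knot, presented as the closure of an $n$-strand braid. The
\textit{original knot DGA} is that of \cite[Definition~2.9]{Ng1}; we
recall its differential in Section~\ref{sec:original}.

The \textit{noncommutative knot DGA} of \cite{EENS} and
\cite[Appendix]{Ng4} is the free product of
$\Z[\lambda^{\pm1},\mu^{\pm1}]$ with a free algebra. Its generators fill
$n\times n$ matrices $A$ in degree $0$, $B,C,D$ in degree $1$, and $E,F$
in degree $2$, except that the diagonal entries of $A$ are $1-\mu$ and
those of $B$ are $0$. Up to renaming generators and rescaling them by
units, the differential is
\begin{equation}\label{eq:dga}
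\begin{aligned}
\d A&=0, & \d B&=A-\Lambda\Phi^LA\Phi^R\Lambda^{-1},\\
\d C&=(1-\Lambda\Phi^L)A, & \d D&=A(1-\Phi^R\Lambda^{-1}),\\
\d E&=B-D-C\Phi^R\Lambda^{-1},\qquad & \d F&=B-C-\Lambda\Phi^LD .
\end{aligned}
\end{equation}
Here $\Lambda=\diag(\lambda\mu^w,1,\dots,1)$, with $w$ determined by the
writhe, and $\Phi^L,\Phi^R$ are matrices in the $a_{ij}$ and $\mu^{\pm1}$
determined by the braid. All we need to know about them is that setting
$a_{ij}=0$ and $\mu=1$ turns $\Phi^L$ into the permutation matrix of an
$n$-cycle, and $\Phi^R$ into its inverse. Setting $\lambda=1$ and
$\mu=-1$ gives back the original knot DGA, in the form of
\cite[Proposition~4.8]{Ng1}. As in \cite{CELN,ENS,GL}, we have set the
additional variable $U$ of \cite{Ng4} equal to $1$; this can only weaken
the invariant. We write $HC_*(K;k)$ for the homology with coefficients
in $k$.

In degree $0$ there is a description in terms of the fundamental group,
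which we state for links. Let $L=K_1\cup\dots\cup K_r$ be an ordered
oriented link with group $\pi$, and let $m_i,\ell_i\in\pi$ be a commuting
meridian and Seifert longitude for $K_i$.

\begin{definition}
The \textit{cord algebra} $\C(L;k)$ is the $k$-algebra $\C$ generated by
orthogonal idempotents $e_1,\dots,e_r$ with sum $1$, commuting units
$\lambda_i,\mu_i$ of $e_i\C e_i$, and elements $[g]_{ij}\in e_i\C e_j$
for $g\in\pi$, called cords, subject to
\begin{gather*}
[1]_{ii}=e_i-\mu_i,\qquad
[g]_{ij}[h]_{jl}=[gh]_{il}-[gm_jh]_{il},\\
[\ell_i^am_i^b\,g\,\ell_j^cm_j^d]_{ij}
=\lambda_i^a\mu_i^b\,[g]_{ij}\,\lambda_j^c\mu_j^d .
\end{gather*}
\end{definition}

Conjugating each pair $(m_i,\ell_i)$ by some $h_i$ changes $\C$ by the
isomorphism $[g]_{ij}\mapsto[h_igh_j^{-1}]_{ij}$, so this is a link
invariant. For a knot there is an isomorphism
\begin{equation}\label{eq:cordHC}
HC_0(K;k)\cong\C(K;k)
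\end{equation}
which fixes $\lambda,\mu$ and sends the entries of $A$ to cords, up to
sign; see \cite[Theorem~1.1]{CELN} and \cite[Section~4]{Ng4}. For the
relation to the DGA of a link, which we will not use, see \cite{BEY}.

\subsection{Main results}

In the next three theorems, $k$ is $\Z$ or any field.

\begin{theorem}\label{thm:knot}
For oriented knots $K$ and $K'$, the following are equivalent:
\begin{enumerate}
\item $K$ and $K'$ are isotopic;
\item their noncommutative knot DGAs are stable tame isomorphic;
\item there is a $k$-algebra isomorphism $HC_0(K;k)\to HC_0(K';k)$ fixing
$\lambda$ and $\mu$.
\end{enumerate}
If the knots are nontrivial, then every isomorphism as in {\rm(3)} is
given by $[g]\mapsto[\theta(g)]$ for a unique isomorphism $\theta$ of
knot groups preserving the meridian and longitude.
\end{theorem}

The implications $(1)\Rightarrow(2)\Rightarrow(3)$ are the invariance
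theorem of \cite{Ng1}, as lifted in \cite{EENS}. The rest is proved in
Section~\ref{ssec:knotproof}.

\begin{theorem}\label{thm:link}
Two ordered oriented links $L,L'$ with $r$ components are isotopic if and
only if there is a $k$-algebra isomorphism $\C(L;k)\to\C(L';k)$ fixing
every $e_i$, $\lambda_i$ and $\mu_i$.
\end{theorem}

\begin{theorem}\label{thm:unmarked}
Consider knots up to mirrors and inverses.
\begin{enumerate}
\item The $k$-algebra $HC_0(K;k)$ and its bimodule $HC_1(K;k)$ together
determine $K$. In particular, the graded algebra $HC_*(K;k)$
determines~$K$.
\item A given $k$-algebra is isomorphic to $HC_0(K;k)$ for at most two
knots~$K$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:original}
Two two-bridge knots have stable tame isomorphic original knot DGAs if
and only if they have the same determinant.
\end{theorem}

For instance, $4_1$ and $5_1$ have the same original knot DGA. By
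Schubert's classification \cite{BZ}, an odd prime $p$ is the determinant
of at least $(p-1)/4$ two-bridge knots up to mirrors, so arbitrarily many
knots can share this invariant.

The first three theorems for $k=\Z$ follow from the case $k=\mathbb{Q}$
by extending scalars. From now on $k$ is a field, and we drop it from
the notation $\C$ and $HC_*$.

%*********************************************************************
\section{The cord algebra and the group ring}
\label{sec:cord}

\subsection{Ancillary results}

We will use the following facts about a link with exterior
$X\subset S^3$ and group $\pi$.
\begin{itemize}
\item[(F1)] If the link is nonsplit and is not the unknot, then $X$ is
aspherical with incompressible boundary, by the sphere and loop theorems.
In particular, $k\pi$ has global dimension at most $2$.
\item[(F2)] The ring $k\pi$ has no zero divisors, and its units are the
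elements $cg$ with $c\in k^\times$, $g\in\pi$ \cite{Hig,HS}.
\item[(F3)] For a knot, every finitely generated projective $k\pi$-module
is stably free \cite[Sections~17 and~19]{W2}.
\item[(F4)] Two nonsplit ordered oriented links are isotopic if some
isomorphism of their groups takes each pair $(m_i,\ell_i)$ to a conjugate
of $(m_i',\ell_i')$ \cite{W1}.
\end{itemize}

Put $t_i=1-m_i$, and let $\omega=\sum_i k\pi\,t_i\,k\pi$ be the
augmentation ideal. Extend $[\,\cdot\,]_{ij}$ linearly to $k\pi$, and let
$\I\subset\C(L)$ be the span of the cords. The relations show that $\I$
is an ideal and that $\C(L)/\I=\prod_ik[\lambda_i^{\pm1}]$. They also
show that there is a homomorphism $\C(L)\to M_r(k\pi)$ given, in terms of
matrix units, by
\begin{equation}\label{eq:rep}
e_i\mapsto E_{ii},\quad\lambda_i\mapsto\ell_iE_{ii},\quad
\mu_i\mapsto m_iE_{ii},\quad [a]_{ij}\mapsto t_ia\,E_{ij}.
\end{equation}
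By (F2), each map $a\mapsto[a]_{ij}$ is therefore injective.

For the unknot, $\C=k[\lambda^{\pm1},\mu^{\pm1}]/((1-\lambda)(1-\mu))$
and $\I=(1-\mu)$. Until Section~\ref{ssec:linkproof}, let $K$ be a
nontrivial knot, with peripheral subgroup
$P=\langle m,\ell\rangle\cong\Z^2$, and set
\[
t=1-m,\qquad I=t\,k\pi,\qquad R=kP+I\subset k\pi .
\]
The cosets $\langle m\rangle g$ form a basis of $k\pi/I$. Hence
$R=k[\ell^{\pm1}]\oplus I$ and $R\cap\pi=P$, and \eqref{eq:rep}
identifies $(\C(K),\I)$ with $(R,I)$. This is the description of $HC_0$
in \cite{CELN}. As observed there, $R$ has no zero divisors, so it is not
isomorphic to the cord algebra of the unknot. Note that $I$ is an
$(R,k\pi)$-bimodule, isomorphic to $k\pi$ as a right module.

We next lift the conjugation of \cite[Section~6.1]{Ng1} to $R$. Let
$a\mapsto\bar a$ be the linear anti-involution of $k\pi$ which inverts
group elements.

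\begin{lemma}\label{lem:star}
The equation $r^*t=t\bar r$ defines an anti-automorphism $r\mapsto r^*$
of $R$. It satisfies $p^*=p^{-1}$ for $p\in P$ and
$(ta)^*=-t\bar am^{-1}$ for $a\in k\pi$. In particular $I^*=I$.
\end{lemma}

\begin{proof}
The stated formulas solve the equation, and the solution is unique by
(F2). Also $(rs)^*t=t\bar s\bar r=s^*t\bar r=s^*r^*t$. The map is
bijective because $r^{**}=mrm^{-1}$.
\end{proof}

\subsection{A periodic resolution}

Below, elements of free left modules are rows, on which matrices act from
the right. Elements of free right modules are columns.

\begin{proposition}\label{prop:res}
There are a column $g=(g_i)$ and a row $y=(y_i)$ of elements of $\pi$,
and a matrix $\Psi\in M_n(R)$, such that
\begin{gather}
0\to I\xrightarrow{\ \cdot y\ }R^n\xrightarrow{\ \cdot\Psi\ }R^n
\xrightarrow{\ \cdot tg\ }I\to0,\label{eq:left}\\
0\to k\pi\xrightarrow{\ tg\cdot\ }R^n\xrightarrow{\ \Psi\cdot\ }R^n
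\xrightarrow{\ y\cdot\ }k\pi\to0\label{eq:right}
\end{gather}
are exact sequences of left and right $R$-modules respectively. Moreover
$g_1=1$, the elements $g_i^{-1}mg_i$ generate $\pi$, and the reduction of
$\Psi$ modulo $I$ has determinant $1-\ell^{\pm1}$.
\end{proposition}

\begin{proof}
Let $\beta$ be the Artin automorphism of
$F_n=\langle x_1,\dots,x_n\rangle$ given by a braid closing to $K$. Then
$\beta(x_i)=w_ix_{s(i)}w_i^{-1}$ for an $n$-cycle $s$, the element
$\delta=x_1\cdots x_n$ is fixed by $\beta$, and
$\pi=\langle x_i\mid x_i=\beta(x_i)\rangle$, with $m=x_1$. Let
$\mathfrak f$ be the augmentation ideal of $kF_n$.

\medskip
\textbf{Sequences over the group ring.}
The exterior $X$ is the mapping torus of a punctured disk with a solid
torus attached. Replace the punctured disk by a wedge of circles, and
collapse a meridian disk of the solid torus. We obtain a complex homotopy
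equivalent to $X$, with one vertex, $n$ edges, a $2$-cell swept out by
each edge, and a $3$-cell attached along the torus swept out by $\delta$.
Its universal cover is contractible by (F1), so
\begin{equation}\label{eq:fox}
0\to k\pi\xrightarrow{\ \otimes(1-\delta)\ }k\pi\otimes_{F_n}\mathfrak f
\xrightarrow{\ 1-1\otimes\beta\ }k\pi\otimes_{F_n}\mathfrak f
\to\omega\to0
\end{equation}
is exact. Inverting group elements gives the same sequence for
$\mathfrak f\otimes_{F_n}k\pi$. There we may replace $\beta$ by
$\beta^{-1}$ without changing kernels or images.

We now choose bases. Put $\tau_i=1-x_i$ and $u_i=x_1\cdots x_{i-1}$. The
$\tau_i$ are a basis of $\mathfrak f$ as a left module. The elements
$u_i\tau_i=(1-u_ix_iu_i^{-1})u_i$ are a basis as a right module, and
their sum is $1-\delta$. Write $w_i^{-1}=1+\sum_jc_{ij}\tau_j$, and set
\[
\Theta_{ij}=w_i(\delta_{s(i)j}+\tau_{s(i)}c_{ij}),\qquad
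\Theta'_{ij}=w_i(\delta_{s(i)j}+c_{ij}\tau_j),
\]
where $\delta_{ij}$ is the Kronecker symbol. Then
$\beta(\tau_i)=\sum_j\Theta_{ij}\tau_j$ and
$\Theta_{ij}\tau_j=\beta(\tau_i)\Theta'_{ij}$. Comparing coefficients of
$\tau_j$ in $\beta(1-\delta)=1-\delta$ gives
$\sum_i\beta(u_i)\Theta_{ij}=u_j$, and hence
$\sum_i\beta(u_i\tau_i)\Theta'_{ij}=u_j\tau_j$. Thus, over $k\pi$, the
matrix of $1\otimes\beta$ is $\Theta$ and that of $\beta^{-1}\otimes1$ is
$\Theta'$.

In $\pi$, let $g_1=1$ and $g_{s(i)}=g_iw_i$ whenever $s(i)\ne1$, so that
$x_i=g_i^{-1}mg_i$. The elements $p_i=g_iw_ig_{s(i)}^{-1}$ are all
trivial but one. That one is $w_1w_{s(1)}\cdots w_{s^{n-1}(1)}$, the
usual word for a longitude, so it has the form $\ell^{\pm1}m^j$. Define
\[
S_{ij}=\delta_{ij}-p_i\delta_{s(i)j},\qquad
H_{ij}=g_iw_ic_{ij}g_j^{-1},\qquad y_j=u_jg_j^{-1}.
\]
Conjugation by $\diag(g_i)$ takes $1-\Theta$ to $\Psi:=S-tH$ and
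$1-\Theta'$ to $\Psi':=S-Ht$. The two versions of \eqref{eq:fox} become
\begin{gather}
0\to k\pi\xrightarrow{\ \cdot y\ }k\pi^n\xrightarrow{\ \cdot\Psi\ }k\pi^n
\xrightarrow{\ \cdot tg\ }\omega\to0,\label{eq:foxleft}\\
0\to k\pi\xrightarrow{\ g\cdot\ }k\pi^n\xrightarrow{\ \Psi'\cdot\ }k\pi^n
\xrightarrow{\ yt\cdot\ }\omega\to0.\label{eq:foxright}
\end{gather}

\medskip
\textbf{Sequences over $R$.}
The matrix $\Psi$ has entries in $R$. Modulo $I$ it is $S$, with
determinant $1-\ell^{\pm1}$. Multiplying \eqref{eq:foxleft} on the left
by $t$, we see that \eqref{eq:left} is a complex with an exact subcomplex
$0\to I\to I^n\to I^n\to t\omega\to0$. Since $\Psi t=t\Psi'$, we see from
\eqref{eq:foxright} that \eqref{eq:right} is a complex with an exact
subcomplex $0\to k\pi\to I^n\to I^n\to\omega\to0$. In both cases the
quotient complex is
\[
0\to(R/I)^n\xrightarrow{\ S\ }(R/I)^n\to k\to0,
\]
where the last map adds the augmentations of the entries. This is exact,
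because that map is onto and $S$ is injective with one-dimensional
cokernel.
\end{proof}

Primes will denote the objects attached to a second nontrivial knot $K'$.

\begin{proposition}\label{prop:extend}
Let $f\colon R\to R'$ be a $k$-algebra isomorphism with $f(I)=I'$. Then
$f$ is induced by a unique isomorphism $\theta\colon\pi\to\pi'$, and
$\theta(m)=m'^{\pm1}$, $\theta(\ell)=\ell'^{\pm1}$.
\end{proposition}

\begin{proof}
By \eqref{eq:left}, a map of left $R$-modules $I\to R$ is determined by
the column of its values on the $tg_i$, and this column is killed by
$\Psi$. By \eqref{eq:right}, it equals $tga$ for a unique $a\in k\pi$. So
the endomorphisms of the left module $I$ are exactly the right
multiplications by elements of $k\pi$. Transporting endomorphisms by $f$
gives an isomorphism $\tilde f\colon k\pi\to k\pi'$ with
$f(xa)=f(x)\tilde f(a)$ for $x\in I$. By (F2) it is the unique extension
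of $f$, and $\tilde f(h)=\chi(h)\theta(h)$ for $h\in\pi$, where $\theta$
is a group isomorphism and $\chi\colon\pi\to k^\times$ is a character.

Since $1-\chi(m)\theta(m)\in I'$, we have $\chi(m)=1$ and
$\theta(m)\in\langle m'\rangle$. Meridians generate first homology, so
$\chi=1$ and $\theta(m)=m'^{\pm1}$. Finally $\theta(P)=P'$ because
$P=R\cap\pi$, and $\ell$ generates $P\cap[\pi,\pi]$.
\end{proof}

%*********************************************************************
\section{Completeness proofs}
\label{sec:complete}

\subsection{Standard ideals}

Call an ideal $J\subset R$ \textit{standard} if $J=f^{-1}(I')$ for some
nontrivial knot $K'$ and some $k$-algebra isomorphism $f\colon R\to R'$.
In this section we show that $R$ has at most two standard ideals.

We use some formal properties of stable categories \cite{Bu}, which hold
over any ring. A left module is \textit{totally reflexive} if it is a
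cokernel in a doubly infinite exact complex of finitely generated
projectives whose dual is also exact. Let $\sHom$ denote $\Hom$ modulo
the maps which factor through a projective. With these morphisms, the
totally reflexive modules form a triangulated category $\St$, in which
the syzygy functor $\Omega$ is inverse to the shift. Two modules are
isomorphic in $\St$ precisely when they become isomorphic after adding
finitely generated projectives.

Put $G=tgy\in M_n(R)$. By Proposition~\ref{prop:res}, the periodic
complex
\begin{equation}\label{eq:periodic}
\cdots\to R^n\xrightarrow{\ \Psi\ }R^n\xrightarrow{\ G\ }R^n
\xrightarrow{\ \Psi\ }R^n\to\cdots
\end{equation}
is exact both on rows and on columns. So $I$ is totally reflexive, and
$\Omega^2I\cong I$ in $\St$. For any left module $Y$, let $\Psi$ and $G$
act on columns in $Y^n$, and define
\begin{align*}
h^0(Y)&=\ker\Psi/\im G=\sHom(I,Y),\\
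h^1(Y)&=\ker G/\im\Psi=\sHom(\Omega I,Y),
\end{align*}
with superscripts read modulo $2$. Short exact sequences give long exact
sequences, and $h^*(R)=0$. By \eqref{eq:right} we also have
$\Tor_i^R(k\pi,Y)=h^{i+1}(Y)$ for $i>0$.

Modulo $I$ we have $G=0$ and $\det\Psi=1-\ell^{\pm1}$. Hence
$h^0(R/I)=0$ and $h^1(R/I)=k$, so
\begin{equation}\label{eq:hI}
h^0(I)=k,\qquad h^1(I)=0.
\end{equation}
Applying this to $K'$, we see that every standard ideal $J$ is totally
reflexive, with $\sHom(J,J)=k$.

\begin{lemma}\label{lem:finite}
If $J$ is standard, then $h^i(R/J)\cong h^{i+1}(J)$ is finite-dimensional
over $k$.
\end{lemma}

\begin{proof}
We have $R/J=k[z^{\pm1}]$ with $z=f^{-1}(\ell')$, so $h^i(R/J)$ is a
finitely generated $k[z^{\pm1}]$-module. Right multiplication by $z$ acts
on the sequence $0\to J\to R\to R/J\to0$. It acts on $h^{i+1}(J)$ as a
scalar, because $\sHom(J,J)=k$.
\end{proof}

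\begin{lemma}\label{lem:detect}
If $Y$ is totally reflexive and $h^*(Y)=0$, then $Y=0$ in $\St$.
\end{lemma}

\begin{proof}
We have $\Tor_i^R(k\pi,Y)=0$ for $i>0$. Since $I\cong k\pi$ as a right
module, also $\Tor_i^R(R/I,Y)=0$ for $i>1$. The rings $k\pi$ and $R/I$
have global dimension at most $2$ and $1$. Hence $\Tor_i^R(N,Y)=0$ for
$i>2$ whenever $N$ is a right module over either of them.

Now let $N$ be any right $R$-module. The source of $N\otimes_RI\to N$ is
a $k\pi$-module, while the kernel $\Tor_1^R(N,R/I)$ and the cokernel
$N/NI$ are $R/I$-modules. So $\Tor_i^R(N,Y)=0$ for $i>3$. Thus
$\Omega^3Y$ is flat and finitely presented, and therefore projective.
\end{proof}

\begin{lemma}\label{lem:dichotomy}
A standard ideal $J$ is isomorphic in $\St$ to $I$ or to $\Omega I$.
\end{lemma}

\begin{proof}
Bases of $h^0(J)$ and $h^1(J)$, which are finite by
Lemma~\ref{lem:finite}, give a map
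$I^{\oplus a}\oplus(\Omega I)^{\oplus b}\to J$. By \eqref{eq:hI} it
induces an isomorphism on $h^*$. Its cone vanishes by
Lemma~\ref{lem:detect}, so it is an isomorphism in $\St$. Then
$1=\dim\sHom(J,J)=a^2+b^2$.
\end{proof}

For a standard ideal $J$, let $N_J$ be the field of fractions of $R/J$.
Since $\Psi$ is invertible over $N_I$, the presentation \eqref{eq:left}
gives $N_I\otimes_RI=0$. Applying this to $K'$ gives $N_J\otimes_RJ=0$.

\begin{lemma}\label{lem:rank}
If $Q$ is a finitely generated projective left $R$-module, then the
dimension of $N_J\otimes_RQ$ over $N_J$ is the same for all standard
ideals $J$.
\end{lemma}

\begin{proof}
Write $N=N_J$. Localizing Lemma~\ref{lem:finite} gives $h^*(N)=0$, so the
ranks of $\Psi$ and $G$ over $N$ add up to $n$. Hence \eqref{eq:periodic}
is exact on rows over $N$ as well, and $\Tor_i^R(N,I)=0$ for $i>0$. The
Euler characteristic $\chi(Y)=\sum(-1)^i\dim_N\Tor_i^R(N,Y)$ is thus
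defined for $I$ and $R/I$, and $\chi(I)+\chi(R/I)=1$.

Let $q=\dim_k(k\otimes_RQ)$, where $R$ acts on $k$ by the augmentation.
As $R/I$ is a principal ideal domain, $Q/IQ\cong(R/I)^{\oplus q}$. By
(F3), $k\pi\otimes_RQ$ is stably free of rank $q$. Tensoring with $I$
over $k\pi$ gives $IQ\oplus I^{\oplus j}\cong I^{\oplus(q+j)}$ for some
$j$. Therefore
\[
\dim_N(N\otimes_RQ)=\chi(IQ)+\chi(Q/IQ)=q\chi(I)+q\chi(R/I)=q.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:two}
There is at most one standard ideal $J\neq I$, and it satisfies
$J\cong\Omega I$ in $\St$.
\end{proposition}

\begin{proof}
Suppose that $J$ is standard and $J\cong I$ in $\St$. Then
$J\oplus Q_1\cong I\oplus Q_2$ with $Q_1,Q_2$ finitely generated
projective. Tensor with $N_I$ and with $N_J$. By Lemma~\ref{lem:rank},
\[
\dim(N_I\otimes_RJ)-0=0-\dim(N_J\otimes_RI),
\]
so both spaces vanish. Hence $J$ maps to zero in $N_I$ and $I$ maps to
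zero in $N_J$; that is, $J=I$.

By Lemma~\ref{lem:dichotomy}, every other standard ideal is isomorphic to
$\Omega I$ in $\St$. Two such ideals are then isomorphic to each other.
They coincide by the first paragraph, applied to a knot $K'$ for which
one of them corresponds to $I'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:knot}}
\label{ssec:knotproof}

Assume (3). Since $HC_0$ detects the unknot, we may suppose that both
knots are nontrivial. We are given $f\colon R\to R'$ with $f(m)=m'$ and
$f(\ell)=\ell'$. By Proposition~\ref{prop:extend} and (F4), it suffices
to show that $J=f^{-1}(I')$ equals $I$. Suppose that it does not.

\medskip
\textbf{Conjugation preserves $J$.}
The isomorphism $R\to R'$ which sends $r^*$ to $f(r)^*$ takes $J^*$ to
$I'$. So $J^*$ is standard. It differs from $I^*=I$, and hence $J^*=J$ by
Proposition~\ref{prop:two}. Write $M=R/J=k[z^{\pm1}]$, where $\ell$ maps
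to $z$ and $m$ maps to $1$. By Lemma~\ref{lem:star}, conjugation induces
the involution $z\mapsto z^{-1}$ of $M$, which we denote by a bar.

\medskip
\textbf{A skew-hermitian matrix.}
Define $\Gamma\in M_n(R)$ by $\Gamma_{ij}=tg_ig_j^{-1}$. Then
$(\Gamma_{ij})^*=-\Gamma_{ji}m^{-1}$. As $m$ maps to $1$, the image of
$\Gamma$ over $M$ satisfies $\bar\Gamma^T=-\Gamma$.

The elements $g_j^{-1}$ generate $k\pi$ as a right $R$-module: their span
contains $g_1^{-1}=1$ and also
$\sum_jg_j^{-1}t\,k\pi=\sum_j(1-g_j^{-1}mg_j)k\pi=\omega$. The $y_j$
generate it too, by \eqref{eq:right}. Hence the columns of $\Gamma$ and
those of $G$ span the same submodule $tg\,k\pi$ of $R^n$, and so
$\Gamma M^n=GM^n$.

Since $J\cong\Omega I$ in $\St$, we have
\[
\ker(\Psi\colon M^n\to M^n)/\Gamma M^n=h^0(M)\cong h^1(J)
\cong\sHom(\Omega I,\Omega I)=k .
\]
The quotient $M^n/\ker\Psi$ is torsion-free. So the torsion submodule of
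$M^n/\Gamma M^n$ has dimension exactly $1$ over $k$.

\medskip
\textbf{Parity.}
The kernel of $\Gamma$ is a direct summand of $M^n$. Choose
$Z\in GL_n(M)$ whose last columns are a basis for it. Since $\Gamma$ is
skew-hermitian, $\bar Z^T\Gamma Z=\Gamma_0\oplus0$ with $\Gamma_0$
skew-hermitian and $\Delta=\det\Gamma_0\ne0$. The torsion submodule of
$M^n/\Gamma M^n$ is the cokernel of $\Gamma_0$. Its dimension is the span
of $\Delta$, that is, the difference between its highest and lowest
exponents. But $\Delta(z^{-1})=\pm\Delta(z)$, so the span is even. This
contradiction proves the theorem. \qed

\subsection{Proof of Theorem~\ref{thm:link}}
\label{ssec:linkproof}

Let $f\colon\C(L)\to\C(L')$ fix every $e_i,\lambda_i,\mu_i$. Setting
$e_j=0$ removes the generators with index $j$ and imposes
$[gh]_{il}=[gm_jh]_{il}$ on the others. The result is the cord algebra of
$L\setminus K_j$. So $f$ induces an isomorphism of the same kind for
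every sublink. For a single component, that isomorphism preserves the
span of the cords, by Section~\ref{ssec:knotproof} or, for the unknot,
because this span is $(1-\mu)$. The ideal $\I$ is the intersection of the
preimages of these spans, so $f(\I)=\I'$.

Assume that $r\ge2$. As a left module, $\I$ is a sum of $r$ copies of
$Y=\I e_1=\bigoplus_i[k\pi]_{i1}$, on which cords act by
$[a]_{ij}[b]_{j1}=[at_jb]_{i1}$.

\medskip
\textbf{Nonsplit links.}
Suppose that $L$ is nonsplit. An endomorphism of $Y$ consists of linear
maps $\varphi_i\colon k\pi\to k\pi$, and these satisfy
\[
\varphi_i(at_jb)=at_j\varphi_j(b).
\]
So the $\varphi_i$ all restrict to the same left $k\pi$-linear map
$\omega\to k\pi$. By (F1), the universal cover $\tilde X$ is contractible
and its boundary consists of planes. Duality then gives
$\operatorname{Ext}^1_{k\pi}(k,k\pi)=H_2(\tilde X,\d\tilde X;k)=0$. Hence
our map on $\omega$ is right multiplication by some $c\in k\pi$. From
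$t_j\varphi_j(b)=t_jbc$ we get $\varphi_j(b)=bc$. Thus the endomorphisms
of $Y$ are the right multiplications by $k\pi$, and those of $\I$ are the
right multiplications by $M_r(k\pi)$. In particular $Y$ is
indecomposable, by (F2).

If $L'$ is also nonsplit, then $f$ induces an isomorphism
$\tilde f\colon M_r(k\pi)\to M_r(k\pi')$ compatible with \eqref{eq:rep}.
It fixes each $E_{ii}$, so $\tilde f(E_{1j})=v_jE_{1j}$ for a unit $v_j$.
Its $(1,1)$ corner is an isomorphism $k\pi\to k\pi'$ taking
$(m_j,\ell_j)$ to $v_j(m_j',\ell_j')v_j^{-1}$. Passing to units modulo
scalars and using (F2) and (F4), we find that $L$ and $L'$ are isotopic.

\medskip
\textbf{Split links.}
Suppose that $L$ is the split union of $L_1$ and $L_2$. Then
$\pi=\pi_1*\pi_2$, and we may choose each $(m_i,\ell_i)$ in the
appropriate factor. We have $\omega=k\pi\,\omega_1\oplus k\pi\,\omega_2$,
where $\omega_a$ is the augmentation ideal of $k\pi_a$. For $a=1,2$, the
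subspace
\[
Y_a=\sum_i[k\pi\,\omega_a]_{i1}+\sum_{K_i\subset L_a}k\,[1]_{i1}
\]
is a nonzero submodule of $Y$, and $Y=Y_1\oplus Y_2$.

So $Y$ detects whether a link is split. It follows that a sublink of $L$
is nonsplit exactly when the corresponding sublink of $L'$ is. In that
case the two are isotopic, by the above or by Theorem~\ref{thm:knot}.
Every link is the split union of its maximal nonsplit sublinks, so $L$
and $L'$ are isotopic. \qed

%*********************************************************************
\section{Forgetting the meridian and longitude}
\label{sec:unmarked}

We now prove Theorem~\ref{thm:unmarked}; as before, we may assume that
the knots are nontrivial. If some isomorphism $R\to R'$ takes $I$ to
$I'$, then $K$ and $K'$ agree up to mirrors and inverses, by
Proposition~\ref{prop:extend} and (F4). Part (2) therefore follows from
Proposition~\ref{prop:two}. For part (1), we show that $HC_1$ singles out
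$I$ among the standard ideals.

Let $f\colon R\to R'$ be an isomorphism, let $J=f^{-1}(I')$, and let
$\epsilon\colon R\to R'/I'=k[z^{\pm1}]$ be the induced map, with $z$ the
class of $\ell'$. Extend all scalars to the field $\F=k(x,y)$ of rational
functions in two variables. Setting $z=x$ or $z=y$ in $\epsilon$ gives
homomorphisms $\epsilon_x,\epsilon_y\colon R\to\F$, and so
one-dimensional modules $\F_x,\F_y$. Define
\[
W(f)=\F_x\otimes_RHC_1(K)\otimes_R\F_y .
\]

Let $\A$ be the DGA \eqref{eq:dga}, and let $V$ be the graded vector
space spanned by its generators other than $\lambda^{\pm1},\mu^{\pm1}$.
Give $V$ the bilinearized differential of \cite{BC}: in each word, keep
one generator from $V$ in all possible ways, and apply $\epsilon_x$ on
its left and $\epsilon_y$ on its right.

\begin{lemma}\label{lem:W}
We have $\dim W(f)=\dim H_2(V)$.
\end{lemma}

\begin{proof}
Put $\mathcal Z=\F[\lambda^{\pm1},\mu^{\pm1}]$. Since $\A$ is obtained
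from $\mathcal Z$ by freely adjoining $V$, there is an exact sequence of
differential bimodules
\[
0\to\A\otimes V\otimes\A\to\A\otimes_{\mathcal Z}\A\to\A\to0 .
\]
The unit $f^{-1}(\ell')$ lies in $k^\times P$, by (F2). So $\epsilon_x$
and $\epsilon_y$ differ on $\mathcal Z$, and
$\Tor^{\mathcal Z}_*(\F_x,\F_y)=0$. The sequence then gives
$\Tor^\A_{j+1}(\F_x,\F_y)\cong H_j(V)$.

Next, $\Tor^R_*(\F_x,\F_y)=0$. To see this, we may replace $K$ by $K'$
and assume that $f$ is the identity. Then $\epsilon_x(\Psi)$ is
invertible and $\epsilon_x(G)=0$, so $\Tor_*^R(\F_x,I)=0$. By change of
rings, $\Tor^R_*(\F_x,\F_y)=\Tor^{R/I}_*(\F_x,\F_y)=0$.

Now use the Eilenberg--Moore spectral sequence
\[
E^2_{pq}=\Tor^{HC_*}_{p,q}(\F_x,\F_y)\Longrightarrow
\Tor^\A_{p+q}(\F_x,\F_y).
\]
We have just shown that $E^2_{p0}=0$ for all $p$. The bar complex shows
that $E^2_{0q}=0$ for $q>0$ and that $E^2_{11}=W(f)$. Hence $H_0(V)=0$
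and $H_1(V)\cong W(f)$. Finally, $V$ has Euler characteristic
$(n^2-n)-(3n^2-n)+2n^2=0$.
\end{proof}

\begin{lemma}\label{lem:Wvanish}
If $K'=K$ and $f$ is the identity, then $W(f)=0$. If $J\ne I$, then
$W(f)\ne0$.
\end{lemma}

\begin{proof}
Put $L=\epsilon_x(\Lambda\Phi^L)$ and $M=\epsilon_y(\Phi^R\Lambda^{-1})$.
In $V$ we have
\[
\d E=B-D-CM,\qquad\d F=B-C-LD .
\]

Suppose that $f$ is the identity. Then $\epsilon$ kills the $a_{ij}$ and
sends $\mu$ to $1$. So $L=L_x$ and $M=L_y^{-1}$, where $L_z$ is the
matrix of an $n$-cycle with one entry $1$ replaced by $z$. A chain
$\tr(XE+YF)$, with $X,Y\in M_n(\F)$, is a cycle exactly when $Z=X+Y$ is
diagonal, $Y=-MX$, and $X=-YL$. These imply $Z=MZL$, that is,
$L_yZ=ZL_x$. Going once around the cycle gives $yZ_{ii}=xZ_{ii}$, so
$Z=0$. Then $X(1-L)=0$, and $\det(1-L)=1-x$ forces $X=Y=0$. Thus
$H_2(V)=0$.

Suppose that $J\ne I$. By \eqref{eq:cordHC}, the entries of $A$ lie in
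$I$. They generate it as an ideal, since the quotient by them is
generated by $\lambda^{\pm1}$. Also $I\not\subset J$, because $R/I$ and
$R/J$ are both Laurent polynomial rings in one variable. Hence
$\epsilon(A)\ne0$. The relations $\d C$ and $\d D$ give
$(1-L)\epsilon_x(A)=0$ and $\epsilon_y(A)(1-M)=0$, so $1-L$ and $1-M$ are
singular. Choose a nonzero row $\xi$ and column $\eta$ with $\xi(1-L)=0$
and $(1-M)\eta=0$. Since $\d(E-F)=C(1-M)-(1-L)D$, the chain
$\xi(E-F)\eta$ is a nonzero cycle of top degree. Thus $H_2(V)\ne0$.
\end{proof}

If $f$ is covered by an isomorphism of bimodules $HC_1(K)\to HC_1(K')$,
then $W(f)$ is isomorphic to $W(\mathrm{id})$ for the knot $K'$. By
Lemma~\ref{lem:Wvanish} it vanishes, and so $J=I$. This completes the
proof of Theorem~\ref{thm:unmarked}. \qed

%*********************************************************************
\section{The original knot DGA}
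\label{sec:original}

We attach a DGA to a presentation of an involutory quandle, extending to
such presentations the definition by knot diagrams in \cite{Ng3}.
Theorem~\ref{thm:original} will then be a chain-level form of the known
fact that the involutory quandle of a two-bridge knot is dihedral; see
\cite{CHMS}. In this section we work over $\Z$, with the conventions of
\cite{Ng1}.

\subsection{The DGA of a presentation}

Let $\A_n$ be the free ring on the $a_{ij}$, $i\ne j$, and let
$A=(a_{ij})$ with $a_{ii}=-2$. Conjugation is the anti-involution
$a_{ij}\mapsto a_{ji}$, and $\dagger$ denotes conjugate transpose. For
rows $u,v\in\A_n^n$, put
\[
\langle u,v\rangle=uAv^\dagger,\qquad
u\tri v=-u-\langle u,v\rangle v .
\]
If $\langle w,w\rangle=-2$, then expanding gives
$\langle u\tri w,v\tri w\rangle=\langle u,v\rangle$ and
\begin{equation}\label{eq:kei}
w\tri w=w,\quad (u\tri w)\tri w=u,\quad
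(u\tri v)\tri w=(u\tri w)\tri(v\tri w).
\end{equation}
Let $\K_n$ be the closure under $\tri$ of the standard basis
$x_1,\dots,x_n$. Every $w\in\K_n$ has $\langle w,w\rangle=-2$.

\begin{definition}
A \textit{presentation} consists of the generators $x_1,\dots,x_n$ and a
finite list of \textit{relations} $(u_j,v_j)\in\K_n\times\K_n$. Let $U,V$
be the matrices with rows $u_j,v_j$. The DGA of the presentation is
obtained from $\A_n$ by freely adjoining matrices of generators $B,C$ in
degree $1$ and $D$ in degree $2$, and generators $e_j$ in degree $2$,
with
\begin{align*}
\d B&=(U-V)A, & \d D&=B(U-V)^\dagger-(U-V)C,\\
\d C&=A(U-V)^\dagger, & \d e_j&=(BU^\dagger+VC)_{jj}.
\end{align*}
\end{definition}

Note that $\d^2e_j=\langle u_j,u_j\rangle-\langle v_j,v_j\rangle=0$. By
\cite[Proposition~6.2]{Ng1}, a braid has $\Phi^R=(\Phi^L)^\dagger$. By
\cite[Propositions~4.4 and~4.7, Lemma~4.6]{Ng1}, multiplying the braid on
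the right by $\sigma_i$ changes the rows of $\Phi^L$ by
\begin{equation}\label{eq:braid}
(v_i,v_{i+1})\mapsto(v_{i+1}\tri v_i,\ v_i).
\end{equation}
So these rows lie in $\K_n$, and the original knot DGA is the DGA of the
presentation with $U=1$ and $V=\Phi^L$.

Given an extra generator $x_0$ and $w\in\K_n$, we can substitute $w$ for
$x_0$. Namely, let $\rho\colon\A_{n+1}\to\A_n$ be the retraction with
$\rho(a_{0i})=\langle w,x_i\rangle$ and
$\rho(a_{i0})=\langle x_i,w\rangle$, and extend it semilinearly to rows
by $\rho(x_0)=w$ and $\rho(x_i)=x_i$. Then $\rho$ respects the pairing
and $\tri$.

\begin{proposition}\label{prop:moves}
The following moves preserve the stable tame isomorphism class of the DGA
of a presentation:
\begin{enumerate}
\item replacing a relation $(u,v)$ by $(v,u)$;
\item replacing a relation $(u,v)$ by $(u\tri x_i,v\tri x_i)$;
\item deleting a generator $x_0$ and a relation $(x_0,w)$ with
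$w\in\K_n$, and applying $\rho$ to the other relations.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\M$ be the free left module over the DGA on the $x_i$ in degree $0$
and symbols $y_j$ in degree $1$, with $\d y_j=u_j-v_j$. Let $\M^\dagger$
be the free right module on $x_i^\dagger,y_j^\dagger$, with
$\d y_j^\dagger=u_j^\dagger-v_j^\dagger$. Define a pairing of $\M$ with
$\M^\dagger$, left linear in the first variable and right linear in the
second, by
\begin{equation}\label{eq:gram}
x_i\circ x_j^\dagger=a_{ij},\quad y_i\circ x_j^\dagger=b_{ij},\quad
x_i\circ y_j^\dagger=c_{ij},\quad y_i\circ y_j^\dagger=-d_{ij}.
\end{equation}
The formulas for $\d B,\d C,\d D$ say exactly that $\circ$ obeys the
Leibniz rule. Call $(p,q,e)$ a \textit{witness} for $(u,v)$ if
\[
\d p=u-v,\qquad\d q=u^\dagger-v^\dagger,\qquad
\d e=p\circ u^\dagger+v\circ q .
\]
Thus $(y_j,y_j^\dagger,e_j)$ is a witness for $(u_j,v_j)$. Suppose that
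we replace the $j$th relation by a pair which has a witness in the old
DGA. Substituting this witness for $(y_j,y_j^\dagger,e_j)$, and using
\eqref{eq:gram}, defines a chain map from the new DGA to the old one.

Order the generators as follows: those not involving the $j$th relation;
then the $b_{ji},c_{ij}$; then the $d_{jl},d_{lj}$ with $l\ne j$; then
$d_{jj}$; then $e_j$. For each witness used below, the chain map sends
every generator to plus or minus itself, plus a polynomial in earlier
generators. It is therefore a tame isomorphism.

\medskip
\textbf{Move (1).}
Use the witness $(-y_j,-y_j^\dagger,d_{jj}-e_j)$.

\medskip
\textbf{Move (2).}
The maps $Tp=-p-(p\circ x_i^\dagger)x_i$ and
$T^\dagger q=-q-x_i^\dagger(x_i\circ q)$ commute with $\d$, and
$Tp\circ T^\dagger q=p\circ q$. So $(Ty_j,T^\dagger y_j^\dagger,e_j)$ is
a witness for the new relation. The resulting map fixes $b_{ji}$ and
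$c_{ij}$ for this $i$, and we list these two first in their group.

\medskip
\textbf{Move (3).}
Give the relation $(x_0,w)$ the index $0$. Suppose first that all other
relations lie in $\K_n\times\K_n$. Then the smaller DGA is a subalgebra
of the larger one, closed under $\d$. The remaining generators fall into
pairs, as follows, where $i,j\geq1$:
\begin{gather*}
\d b_{0i}=a_{0i}-\langle w,x_i\rangle,\qquad
\d c_{i0}=a_{i0}-\langle x_i,w\rangle,\\
\d d_{j0}=b_{j0}+\cdots,\quad\d d_{0j}=-c_{0j}+\cdots,\quad
\d e_0=b_{00}+\cdots,\quad\d d_{00}=-c_{00}+\cdots.
\end{gather*}
Each omitted term involves only the smaller DGA and generators from
earlier pairs. Taking the right hand sides as new generators is a tame
change of variables, and it exhibits the larger DGA as an iterated
stabilization of the smaller one.

In general, let $\mathcal D$ be the DGA on $x_0,\dots,x_n$ with only the
relation $(x_0,w)$. By what we have just shown, $H_1(\mathcal D)=0$, and
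every element of $\ker\rho\subset\A_{n+1}$ is a boundary in $\mathcal D$.
Fix $j\ge1$, and let $\alpha$ be the coefficient of $x_0$ in $v=v_j$. The
entries of $v-\rho(v)-\alpha(x_0-w)$ lie in $\ker\rho$. So
$v-\rho(v)=\d p$ for some $p$ in the module $\M$ of $\mathcal D$, and
similarly $v^\dagger-\rho(v)^\dagger=\d q$. The element
$p\circ v^\dagger+\rho(v)\circ q$ of $\mathcal D$ has differential
$\langle v,v\rangle-\langle\rho(v),\rho(v)\rangle=0$, so it equals $\d e$
for some $e\in\mathcal D$. By the Leibniz rule,
\[
(y_j+p,\ y_j^\dagger+q,\ e_j+e-p\circ y_j^\dagger)
\]
is a witness for $(u_j,\rho(v_j))$. We may therefore replace $v_j$ by
$\rho(v_j)$ and, using move (1), $u_j$ by $\rho(u_j)$. Doing so for each
$j$ reduces us to the first case.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:original}}

Cut a knot diagram into edges at all crossings, on both strands, and at
enough further marked points that the edges meeting at any cut are
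distinct. Take one generator for each edge. At a marked point between
$x$ and $x'$, impose the relation $(x',x)$. At a crossing with upper
strand $x,x'$ and lower strand $z,z'$, impose $(x',x)$ and
$(z',z\tri x)$.

Up to the moves of Proposition~\ref{prop:moves}, this presentation is
independent of the choices. Adding a marked point is the inverse of move
(3). Exchanging $x$ and $x'$ makes no difference once $x'$ is deleted by
move (3). Exchanging $z$ and $z'$ is a composition of moves (1) and (2).
The presentation is also unchanged by Reidemeister moves: after we delete
the interior edges by move (3), the relations on the two sides agree by
\eqref{eq:kei}.

Now choose a height function and mark its critical points. Deleting edges
from the top down leaves one generator for each maximum and one relation
for each minimum. In between, the labels on the strands change by
\eqref{eq:braid} or its inverse. For a closed braid we obtain the
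presentation $U=1$, $V=\Phi^L$. Hence any diagram can be used to compute
the original knot DGA.

Let $K$ be a two-bridge knot of determinant $p$, drawn as a $4$-plat.
Define $z_i\in\K_2$ for all $i\in\Z$ by $z_0=x_1$, $z_1=x_2$ and
$z_{i+1}=z_{i-1}\tri z_i$. By \eqref{eq:kei}, the map
$u\mapsto u\tri z_b$ respects $\tri$, fixes $z_b$, and exchanges
$z_{b-1}$ with $z_{b+1}$. Hence $z_a\tri z_b=z_{2b-a}$. The four strands
start with labels $z_0,z_0,z_1,z_1$ and end with labels
$z_a,z_b,z_c,z_d$, giving the relations $(z_a,z_b)$ and $(z_c,z_d)$.

The rule \eqref{eq:braid} preserves the alternating sum of the four
subscripts, so $|a-b|=|c-d|$. It is also the rule for Fox colorings, so
$K$ has $N\gcd(N,a-b)$ colorings modulo $N$. A two-bridge knot of
determinant $p$ has $N\gcd(N,p)$ of them, and therefore $|a-b|=p$. Since
$p$ is odd, move (1) lets us assume that $a$ and $c$ are even. Move (2)
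acts on the subscripts of either relation by $i\mapsto-i$ or
$i\mapsto2-i$, and these generate all maps $i\mapsto\pm i+2j$. So both
relations can be brought to the form $(z_0,z_p)$. The original knot DGA
of $K$ thus depends only on $p$, up to stable tame isomorphism.

Conversely, the degree $0$ homology of this DGA is a free abelian group
of rank $(p+1)/2$ \cite{Ng2}, so the DGA determines $p$. \qed

%*********************************************************************
\begin{thebibliography}{EENS}

\bibitem[BEY]{BEY} Y.~Berest, A.~Eshmatov, W.-K.~Yeung,
\textit{Perverse sheaves and knot contact homology}, arXiv:1610.02438.

\bibitem[BC]{BC} F.~Bourgeois, B.~Chantraine,
\textit{Bilinearized Legendrian contact homology and the augmentation
category}, J. Symplectic Geom. 12 (2014).

\bibitem[Bu]{Bu} R.-O.~Buchweitz,
\textit{Maximal Cohen--Macaulay modules and Tate cohomology},
Math. Surveys Monogr. 262, Amer. Math. Soc. (2021).

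\bibitem[BZ]{BZ} G.~Burde, H.~Zieschang, \textit{Knots}, de Gruyter
(1985).

\bibitem[CELN]{CELN} K.~Cieliebak, T.~Ekholm, J.~Latschev, L.~Ng,
\textit{Knot contact homology, string topology, and the cord algebra},
J. \'Ec. polytech. Math. 4 (2017), 661--780.

\bibitem[CHMS]{CHMS} A.~Crans, J.~Hoste, B.~Mellor, P.~Shanahan,
\textit{Finite $n$-quandles of torus and two-bridge links},
arXiv:1806.05727.

\bibitem[EENS]{EENS} T.~Ekholm, J.~Etnyre, L.~Ng, M.~Sullivan,
\textit{Knot contact homology}, Geom. Topol. 17 (2013).

\bibitem[ENS]{ENS} T.~Ekholm, L.~Ng, V.~Shende,
\textit{A complete knot invariant from contact homology},
Invent. Math. 211 (2018).

\bibitem[GL]{GL} C.~Gordon, T.~Lidman,
\textit{Knot contact homology detects cabled, composite, and torus
knots}, arXiv:1509.01642.

\bibitem[Hi]{Hig} G.~Higman, \textit{The units of group-rings},
Proc. London Math. Soc. 46 (1940).

\bibitem[HS]{HS} J.~Howie, H.~Short, \textit{The band-sum problem},
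J. London Math. Soc. 31 (1985).

\bibitem[N1]{Ng1} L.~Ng,
\textit{Knot and braid invariants from contact homology I},
Geom. Topol. 9 (2005), 247--297.

\bibitem[N2]{Ng2} L.~Ng,
\textit{Knot and braid invariants from contact homology II}, with an
appendix written jointly with S.~Gadgil, Geom. Topol. 9 (2005).

\bibitem[N3]{Ng3} L.~Ng, \textit{Framed knot contact homology},
Duke Math. J. 141 (2008).

\bibitem[N4]{Ng4} L.~Ng,
\textit{A topological introduction to knot contact homology},
arXiv:1210.4803.

\bibitem[Sh]{Sh} V.~Shende,
\textit{The conormal torus is a complete knot invariant},
Forum Math. Pi 7 (2019).

\bibitem[W1]{W1} F.~Waldhausen,
\textit{On irreducible $3$-manifolds which are sufficiently large},
Ann. of Math. 87 (1968).

\bibitem[W2]{W2} F.~Waldhausen,
\textit{Algebraic $K$-theory of generalized free products},
Ann. of Math. 108 (1978), 135--256.

\end{thebibliography}

\end{document}
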